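# Simplicial and simple 3-polytopes fit on a polynomial grid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every simplicial 3-polytope and every simple 3-polytope with $n$ vertices has a realization with integer coordinates of size $n^{O(1)}$. The same holds whenever each vertex lies in at most three non-triangular faces. The main step shows that every 3-polytope has a real realization in a ball of constant radius in which each vertex is at distance at least $n^{-O(1)}$ from the plane of each face not containing it. We also remove the dependence on the maximum degree from the duality transform of Igamberdiev and Schulz.

## 1. Introduction

All polytopes are convex. A *realization* of a polytope is a combinatorially equivalent polytope, and "face" means 2-dimensional face. By Steinitz's theorem, every 3-connected planar graph is the graph of a 3-polytope with integer vertices. How large the coordinates must be is a long-standing problem [17, Problem 4.16].

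### Previous results

To my knowledge, the best bounds for polytopes with $n$ vertices are the following.

- Ribó Mor, Rote and Schulz [13], combined with Buchin and Schulz [1], give $O(2^{7.21n})$ in general and $O(2^{4.83n})$ if there is a triangular face.
- Pak and Wilson [12] realize simplicial polytopes on a $4n^3\times 8n^5\times(500n^8)^{\tau}$ grid. The "shedding diameter" $\tau$ can be linear in $n$.
- Demaine and Schulz [3] give $O(n^{3\log_2 6})$ for stacked polytopes.
- Igamberdiev and Schulz [10] give $O(n^{9\log_2 6+1})$ for truncated polytopes, the duals of stacked polytopes. Their main theorem takes an integer simplicial polytope with vertices of norm at most $L$ and maximum degree $\Delta$, and realizes its dual with integer coordinates $O(nL^{3\Delta+9})$.

Thus no subexponential bound was known for all simplicial or for all simple 3-polytopes. The transform of [10] gives a polynomial bound for a simple polytope provided that its faces have bounded size and its dual has a polynomial realization.

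### New results

The first theorem removes both of these hypotheses. All implied constants in this paper are absolute.

**Theorem 1.** *Let $P$ be a 3-polytope with $n$ vertices.*

*(a) If $P$ is simplicial, it has a realization with integer coordinates of size $O(n^{118})$.*

*(b) If each vertex of $P$ lies in at most three non-triangular faces, then $P$ has a realization with integer coordinates of size $O(n^{2700})$. In particular, this holds for every simple 3-polytope.*

The geometric part of the proof applies to all 3-polytopes. For $0<\delta\le1$, a *$\delta$-realization* of $P$ consists of vectors $p_v,q_f\in\mathbb R^3$ of norm at most 3, indexed by the vertices and faces of $P$, such that
$$\langle q_f,p_v\rangle=1\quad\text{if }v\in f,\qquad\qquad \langle q_f,p_v\rangle\le1-\delta\quad\text{if }v\notin f.$$
The points $p_v$ then realize $P$, and the points $q_f$ realize its dual (Lemma 11).

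**Theorem 2.** *Every 3-polytope with $n$ vertices has a $\delta$-realization with $\delta=\Omega(n^{-59})$.*

The last theorem improves the duality transform of [10] for every $\Delta$, and bounds its exponent independently of $\Delta$.

**Theorem 3.** *If a simplicial 3-polytope has integer vertices of norm at most $L$ and maximum degree $\Delta$, then its dual has a realization with integer coordinates of size $O(L^{\min(3\Delta+5,\,49)})$.*

The exponents are not optimized, and for stacked and truncated polytopes those of [3, 10] are smaller. I do not obtain polynomial integer coordinates for arbitrary 3-polytopes. For those, Theorem 2 provides the separation, but the rounding must also keep all faces exactly planar.

### Method

As in [13, 14], we lift a Tutte embedding. The new ingredient is the choice of edge weights. We use a Schnyder wood to partition the graph into tripods arranged in a hierarchy of logarithmic depth (Section 2). Areas in a Tutte embedding are probabilities of events in a random spanning forest. Our weights make a lower bound for these probabilities telescope, losing only a constant factor per level (Section 3). We then lift (Section 4) and round (Sections 5–7).

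Balancing by a logarithmic-depth hierarchy and then rounding is the strategy of [3] for stacked polytopes. Recursive removal of tripods is familiar from planar product structure theory [4].

## 2. A hierarchy of tripods

Throughout Sections 2 and 3, $G$ is a 3-connected plane graph with $n$ vertices whose outer face is a triangle $a_1a_2a_3$, in clockwise order. We call the $a_i$ *roots* and the other vertices *inner*. A *corner* is a triple of consecutive vertices on an inner face.

### Schnyder woods

We use the following facts, due to Schnyder [15] for triangulations and to Felsner for 3-connected plane graphs ([6]; see also [7, Chapter 2]). Each edge of $G$ can be given one arc or two opposite arcs, with colours in $\{1,2,3\}$ taken modulo 3, so that the following hold.

**(S1)** Every vertex has exactly one outgoing arc of each colour. These lie on distinct edges $e_1,e_2,e_3$ in clockwise order. Incoming arcs of colour $i$ lie in the closed clockwise sector from $e_{i+1}$ to $e_{i-1}$. At the root $a_i$, the edge $e_i$ is a formal half-edge into the outer face, and the other two outgoing arcs go to the other roots.

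**(S2)** From an inner vertex $v$, the arcs of colour $i$ lead along a path $P_i(v)$ to $a_i$. The three paths from $v$ pairwise meet only in $v$.

Let $R_i(v)$ be the closed region bounded by $P_{i-1}(v)$, $P_{i+1}(v)$ and the edge $a_{i-1}a_{i+1}$. Let $R_i^\circ(v)$ be its interior and $x_i(v)$ the number of faces in it. For roots, let $x_i(a_i)$ be the number of inner faces and $x_j(a_i)=0$ for $j\ne i$.

**(S3)** If $u,v$ are inner and $u\in R_i(v)$, then $R_i(u)\subseteq R_i(v)$. If $u\in R_i^\circ(v)$, then $x_i(u)<x_i(v)$. Along an arc of colour $i$, the coordinate $x_i$ strictly increases and the other two do not increase.

Call a set of inner vertices *convex* if it meets every path $P_j(u)$ in a possibly empty set of consecutive vertices. The set of all inner vertices is convex, and intersections of convex sets are convex.

**Lemma 4.** *The set of vertices in $R_i^\circ(v)$ is convex.*

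*Proof.* Take $i=1$, and let $w\in P_2(v)$. By (S1), the edges at $w$ that lead into $R_1^\circ(v)$ lie in the open clockwise sector from $e_2$ to $e_1$. Hence an arc from $w$ into $R_1^\circ(v)$ has colour 3, and an arc from $R_1^\circ(v)$ to $w$ does not have colour 3. The same statements hold for $w\in P_3(v)$ with colour 2 in place of colour 3.

So a path of colour 1 never enters $R_1^\circ(v)$ from outside. A path of colour $j\in\{2,3\}$ can leave $R_1^\circ(v)$ only by stepping onto $P_j(v)$, which it then follows. In no case does a path leave and return. ∎

**Lemma 5.** *Every nonempty set $D$ of inner vertices contains a vertex $v$ with $|D\cap R_i^\circ(v)|\le\frac23|D|$ for $i=1,2,3$.*

*Proof.* Let $B_i$ be the set of $v\in D$ violating the $i$-th inequality. If $B_i\ne\emptyset$, take $v\in B_i$ minimizing $x_i$. By (S3), $D\cap R_i^\circ(v)$ is disjoint from $B_i$, so $|B_i|<|D|/3$. Hence the three sets $B_i$ do not cover $D$. ∎

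### The decomposition

Start with $D$ equal to the set of all inner vertices. Given a nonempty convex set $D$, choose $v$ by Lemma 5 and put
$$Y=D\cap\bigl(P_1(v)\cup P_2(v)\cup P_3(v)\bigr).$$
We call $Y$ a *tripod* with *centre* $v$. Then recurse on each nonempty set $D\cap R_i^\circ(v)$; these are convex by Lemma 4.

The tripods partition the inner vertices, and the recursion arranges them in a rooted tree. A chain of tripods under the ancestor relation has at most $1+\log_{3/2}n$ members.

The $i$-th *leg* of $Y$ is the part of $P_i(v)$ from $v$ up to and including the first vertex outside $D$. That vertex is the *foot* of the leg, and the last edge of the leg is its *terminal edge*. The three legs form a tree $T_Y$ with three distinct feet. By convexity of $D$, the vertices of $T_Y$ other than the feet are exactly those of $Y$.

*Every foot of $Y$ is a root or lies in a proper ancestor of $Y$.* Indeed, this holds for every neighbour of $D$ outside $D$, by induction: a vertex of $D$ that is adjacent to $D\cap R_i^\circ(v)$ but not in it lies on the boundary of $R_i(v)$, hence in $Y$.

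**Lemma 6.**

*(a) Every leg is an induced path.*

*(b) Two distinct legs share at most one vertex.*

*(c) For an inner vertex $v$, no leg meets all three sets $P_j(v)\setminus\{v\}$.*

*Proof.* (a) Suppose a leg of colour 1 has a chord $uw$, with $u$ before $w$. An arc $u\to w$ would have colour 2 or 3, contradicting (S2) at $u$. So there is an arc $w\to u$, and $w$ is inner by (S1). Its colour is not 1; say it is 2. Then $u\in R_3(w)$ and $w\in R_3(u)$, so $R_3(u)=R_3(w)$. The simple cycle bounding this region contains $P_1(u)$ and its chord $wu$, which is impossible.

(b) Legs of the same tripod share only the centre. Otherwise let the legs belong to $Y\ne Y'$, named so that $Y'$ is not an ancestor of $Y$. The leg of $Y$ avoids $Y'$, so it can contain only the foot of the other leg.

(c) Suppose a leg of colour 1 contains $w_2\in P_2(v)\setminus\{v\}$ and $w_3\in P_3(v)\setminus\{v\}$. By (S3),
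$$x_2(w_2)>x_2(v)\ge x_2(w_3),\qquad x_3(w_3)>x_3(v)\ge x_3(w_2).$$
This is impossible, since $x_2$ and $x_3$ are both non-increasing along the leg. The other colours are symmetric. ∎

### Disjoint paths to the roots

Define a digraph $\vec G$ on the vertices of $G$ as follows. Terminal edges are directed towards their feet, all other leg edges have both directions, and the remaining edges are omitted. A directed path that leaves a tripod moves to a proper ancestor or to a root.

**Lemma 7.**

*(a) Any three vertices not contained in a common leg are joined to the three roots by vertex-disjoint directed paths of $\vec G$.*

*(b) If a corner $(u,v,w)$ is contained in a leg, the same conclusion holds after adding to $\vec G$ one arc out of $v$ along an edge of $G$.*

*Proof.* Let $S$ be a set of at most two vertices. Let $U$ be the set of vertices outside $S$ that cannot reach a root in $\vec G-S$. Then $U$ contains no root, and all out-neighbours of $U$ lie in $U\cup S$.

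*Claim. If $U\neq\emptyset$, then $U\cup S$ is a subpath of a leg, and $S$ is its pair of ends.*

Take a tripod $Y$ of least depth meeting $U$. Its feet are not in $U$. Let $K$ be any component of the subgraph of $T_Y$ induced by $U$. All neighbours of $K$ in $T_Y$ lie in $S$. If $K$ contained the centre, there would be three of them. Thus $S$ consists of two vertices of a leg $\Lambda$ of $Y$, and $K$ is the part of $\Lambda$ strictly between them. In particular $K$ is determined by $S$, so $K=U\cap Y$.

Suppose that $U'=U\setminus\Lambda$ is nonempty. All its out-neighbours lie in $U'\cup\Lambda$. Take a tripod $Y'$ of least depth meeting $U'$, and a component $K'$ of the subgraph of $T_{Y'}$ induced by $U'$. As before, $K'$ contains no foot, and all its neighbours in $T_{Y'}$ lie on $\Lambda$. If $K'$ contains the centre, this contradicts Lemma 6(c). Otherwise a leg different from $\Lambda$ shares two vertices with $\Lambda$, contradicting Lemma 6(b). So $U\subseteq\Lambda$. The foot of $\Lambda$ is not in $U$, so $U=K$. This proves the claim.

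(a) If the paths do not exist, Menger's theorem gives a set $S$ with $|S|\le2$ such that all three vertices lie in $U\cup S$. By the claim they lie in a leg.

(b) By Lemma 6(a), the vertices $u,v,w$ are consecutive on their leg $\Lambda_0$. Since $\deg v\ge3$, the vertex $v$ has a neighbour $v'\notin\Lambda_0$. Add the arc $v\to v'$.

Suppose a set $S$ with $|S|\le 2$ separates $\{u,v,w\}$ from the roots in the enlarged digraph. Then it also does so in $\vec G$. By the claim and Lemma 6(b), $U\cup S$ is a subpath of $\Lambda_0$ that contains $u,v,w$ and has ends $S$. Hence $v\notin S$ and $v'\notin U\cup S$. So $v$ reaches a root through $v'$ while avoiding $S$, a contradiction. Menger's theorem finishes the proof. ∎

## 3. A Tutte embedding with polynomial weights and areas

### The weights

Edges in no leg get weight $\omega_e=1$. Legs are edge-disjoint by Lemma 6(b). We weight them tripod by tripod, treating descendants before ancestors. For $x\in Y$ put
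$$m(x)=\deg_G(x)+\sum_{e\text{ terminal with foot }x}\omega_e,\qquad M=M(Y)=\sum_{x\in Y}m(x).$$
The terminal edges in this sum belong to proper descendants of $Y$, so their weights are already defined. For an edge $e=xy$ of $T_Y$ set
$$\omega_e=\begin{cases}M/3&\text{if $e$ is terminal,}\\ 4M&\text{if $e$ is not terminal and contains the centre,}\\ 4M^2/(m(x)+m(y))&\text{otherwise.}\end{cases}$$

The three terminal edges of a tripod $Y'$ have total weight $M(Y')$. Summing the definition of $M$ over $Y$ and its proper descendants $Y'$ therefore gives
$$M(Y)+\sum_{Y'}M(Y')\le\sum_{x\in V(G)}\deg_G(x)+\sum_{Y'}M(Y').$$
Hence
$$3\le M(Y)\le6n,\qquad 1\le\omega_e\le144n^2.\tag{1}$$

### Areas and forests

Let $\beta:V(G)\to\mathbb R^3$ send $a_i$ to the $i$-th standard basis vector and satisfy
$$\sum_{u\sim v}\omega_{uv}\bigl(\beta(u)-\beta(v)\bigr)=0$$
at every inner vertex $v$. This is the weighted *Tutte embedding*, in barycentric coordinates. Write $[u,v,w]=\det(\beta(u),\beta(v),\beta(w))$. This is the signed area of the triangle $uvw$ relative to the outer triangle.

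A *forest* will mean a spanning forest of $G$ with three trees, each containing one root. The weight $\omega(F)$ of a set of edges $F$ is the product of its edge weights. Let $Z$ be the total weight of all forests. Put $\rho_F(v)=\beta(a_i)$ if $v$ is in the tree of $a_i$.

The next identity is a form of the all-minors matrix-tree theorem (see [2, 8]). We include a proof.

**Lemma 8.** $\displaystyle [u,v,w]=\frac1Z\sum_F\omega(F)\det\bigl(\rho_F(u),\rho_F(v),\rho_F(w)\bigr).$

*Proof.* The two sides agree when $u,v,w$ are roots. By uniqueness of harmonic extension, it suffices to show that the right side is harmonic in each variable. By antisymmetry we need only show that, for inner $u$,
$$\sum_F\sum_{y\sim u}\omega_{uy}\,\omega(F)\det\bigl(\rho_F(y)-\rho_F(u),\rho_F(v),\rho_F(w)\bigr)=0.$$
Consider a term with $d=\rho_F(y)-\rho_F(u)\ne0$. Let $y'$ be the parent of $u$ in $F$, and put $F'=F-uy'+uy$. The map $(F,y)\mapsto(F',y')$ is an involution on such terms, and $\omega_{uy}\omega(F)=\omega_{uy'}\omega(F')$. It replaces the first column $d$ by $-d$ and adds $0$ or $d$ to each other column. So the terms cancel in pairs. ∎

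**Proposition 9.** *There is $\eta=\Omega(n^{-56})$ such that $|[u,v,w]|\ge\eta$ for every corner, and every barycentric coordinate of every inner vertex is at least $\eta$.*

*Proof.* Consider a corner, or a triple consisting of two roots and an inner vertex. The determinant of a triple of the second kind is, up to sign, a barycentric coordinate. Such a triple lies in no leg, since a leg contains at most one root. In both cases Lemma 7 gives disjoint paths $Q_1,Q_2,Q_3$ from the triple to the roots. The extra arc of Lemma 7(b), if used, is the first arc of its path.

All nonzero terms in Lemma 8 have the same sign. This is clear if two of the vertices are roots. For a corner it follows from planarity: three disjoint paths from an inner face to the outer face preserve cyclic order, and cyclic permutations of three objects are even. So the absolute value of the determinant is at least $Z_Q/Z$, where $Z_Q$ is the total weight of the forests containing $Q=Q_1\cup Q_2\cup Q_3$.

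**Step 1: reduction to segments.** Divide the inner vertices of each $Q_i$ into *segments*, the maximal subpaths lying in one tripod. If the extra arc is used, make its tail a separate, *exceptional* segment. Each segment $\sigma$ is followed on its path by an *exit edge* $e_\sigma$. Unless $\sigma$ is exceptional, it is a subpath of a tree $T_Y$, and $e_\sigma$ is a terminal edge of $Y$.

Encode a forest by letting each inner vertex choose the edge to its parent. The weight of a system of choices is the product, over the choosing vertices, of the weights of their chosen edges. Define two sums of such weights:

- $Z'$ runs over the choices at the inner vertices outside $Q$ that lead every such vertex to $Q$.
- $W(\sigma)$ runs over the choices of one incident edge at each vertex of $\sigma$ in which no edge of $\sigma$ is chosen by both its ends.

Then $Z_Q=Z'\omega(Q)$ and $Z\le Z'\prod_\sigma W(\sigma)$. Consequently
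$$\frac{Z_Q}{Z}\ge\prod_\sigma\frac{\omega(\sigma)\,\omega_{e_\sigma}}{W(\sigma)}.\tag{2}$$
The total weight at an inner vertex is $O(n^2)$, so an exceptional segment contributes $\Omega(n^{-2})$.

**Step 2: one segment.** Let $\sigma=v_0\dots v_r$ be a non-exceptional segment in $Y$, and let $M=M(Y)$. We show that
$$\frac{\omega(\sigma)\,\omega_{e_\sigma}}{W(\sigma)}\ge\frac{m(v_0)}{272\,M}.\tag{3}$$
At most two edges of $\sigma$ contain the centre. Therefore
$$\sum_{e\in\sigma}\frac1{\omega_e}\le\frac{2}{4M}+\frac{2M}{4M^2}=\frac1M.\tag{4}$$

Let $g_j$ be the total weight of the edges at $v_j$ that are not edges of $\sigma$. In a choice counted by $W(\sigma)$, let $J$ be the set of indices $j$ for which $v_j$ chooses such an edge. The set $J$ is nonempty, because $\sigma$ has more vertices than edges.

Vertices before the first index of $J$ must point forward, and those after the last must point backward. Between two consecutive indices of $J$, exactly one edge of $\sigma$ is unchosen, and it determines the choices there. By (4), summing over this edge contributes a factor at most $1/M$. Hence
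$$W(\sigma)\le\omega(\sigma)\sum_{J\ne\emptyset}M^{1-|J|}\prod_{j\in J}g_j\le\omega(\sigma)\,M\prod_{j=0}^r\Bigl(1+\frac{g_j}M\Bigr).$$

We bound the last product using $1+s+t\le(1+s)(1+t)$ for $s,t\ge0$. The edges counted in the $g_j$ are of four kinds.

- Edges outside $T_Y$ have total weight at most $m(v_j)$ at $v_j$. Together they contribute at most $\prod_j(1+m(v_j)/M)\le\exp(1)$.
- The exit edge contributes $4/3$.
- There is one further edge of $T_Y$ at $v_0$. Its weight is at most $4M^2/m(v_0)$, so it contributes at most $5M/m(v_0)$.
- If $\sigma$ contains the centre, there is one more edge of $T_Y$, at the centre. It contributes at most $5$.

The product is thus at most $\frac{100\exp(1)}{3}\cdot\frac{M}{m(v_0)}$. Since $\omega_{e_\sigma}=M/3$ and $100\exp(1)<272$, inequality (3) follows.

**Step 3: telescoping.** Suppose the non-exceptional segments of $Q_i$ lie in $Y_1,\dots,Y_k$, in this order. (If there are none, their product is 1.) Each of these tripods is a proper descendant of the next, so $k\le1+\log_{3/2}n$. For $j\ge2$, the first vertex $v_0$ of the $j$-th segment is a foot of $Y_{j-1}$, so $m(v_0)\ge M(Y_{j-1})/3$. The product of the bounds (3) along $Q_i$ is therefore at least
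$$\frac{816^{-k}}{M(Y_k)}=\Omega(n^{-18}),$$
by (1) and $816<(3/2)^{17}$. With three paths and at most one exceptional segment, (2) gives $Z_Q/Z=\Omega(n^{-56})$. ∎

## 4. Lifting: proof of Theorem 2

We use the theorems of Tutte [16] and Maxwell–Cremona in the following standard form [14, Sections 12.2 and 13.1]. Vertices are identified with their images under $\beta$.

**Fact 10.** *Let $G$ be a 3-connected plane graph with a triangular outer face and positive edge weights. Its Tutte embedding is a plane drawing of $G$ with strictly convex faces. There are affine functions $\ell_f$, one for each inner face, such that*
$$\ell_g-\ell_f=\pm\,\omega_{uv}\,[u,v,\cdot\,]$$
*whenever inner faces $f,g$ share the edge $uv$. The sign makes the difference positive on the side of $g$. The $\ell_f$ glue to a convex function $\varphi$, which can be normalized to vanish on the boundary of the outer triangle. The set $\{(p,z):\varphi(p)\le z\le0\}$ is a 3-polytope with the vertices, edges and faces of $G$.*

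The notion of a $\delta$-realization is symmetric under duality. By Euler's formula, $P$ or its dual has a triangular face, and the dual has at most $2n-4$ vertices. So we may assume that $P$ has a triangular face. Take it as the outer face, and apply Fact 10 with the weights of Section 3.

For a face $f$, let $s_f$ be a nonzero affine function that vanishes on the lifted face and is nonnegative on the lifted polytope. Put $\delta=\eta/\sum_e\omega_e$, which is $\Omega(n^{-59})$ by (1). We claim that
$$s_f(u)\ge\delta\max_v s_f(v)\qquad\text{for every vertex }u\notin f.\tag{5}$$

*The outer face.* At the vertices we may take $s_f=-\varphi$. Let $v$ be a vertex minimizing $\varphi$. All barycentric coordinates of an inner vertex $u$ are at least $\eta$, so $u=\eta v+(1-\eta)y$ for some $y$ in the outer triangle. Convexity gives $\varphi(u)\le\eta\varphi(v)$, which implies (5).

*An inner face $f$.* At the vertices we may take $s_f=\varphi-\ell_f$. Summing the differences in Fact 10 along a path of adjacent inner faces gives $\max s_f\le\sum_e\omega_e$. It remains to show that $s_f(u)\ge\eta$ for $u\notin f$.

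Choose $u\notin f$ minimizing $s_f$. A vertex of a polytope that does not minimize an affine function has a neighbour with a smaller value. So $u$ has a neighbour $w\in f$.

In the drawing, we can rotate around $w$ from an edge $ww_0$ of $f$ to the edge $wu$, moving away from $f$, through inner faces and through a total angle less than $\pi$. For inner $w$, one of the two directions works because their angles sum to less than $2\pi$. For a root $w$, rotate inside the outer triangle. Let $ww_0,ww_1,\dots,ww_k=wu$ be the edges met; here $k\ge1$. By Fact 10,
$$s_f(u)=\sum_{j=0}^{k-1}\omega_{ww_j}\,\bigl|[w,w_j,u]\bigr|\ge\bigl|[w,w_{k-1},u]\bigr|\ge\eta,$$
because $(w_{k-1},w,u)$ is a corner. This proves (5).

Property (5) is affinely invariant. By John's theorem [11], some affine image of the polytope contains the ball of radius 1 about the origin and lies in the concentric ball of radius 3. Let $p_v$ be its vertices, and write its face inequalities as $\langle q_f,x\rangle\le1$. Then $|p_v|\le3$ and $|q_f|\le1$. The function $1-\langle q_f,\cdot\rangle$ equals 1 at the origin, so by (5) it is at least $\delta$ at every vertex outside $f$. ∎

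## 5. Perturbation: proof of Theorem 1(a)

**Lemma 11.** *Let points $p_v\in\mathbb R^3$ and affine functions $s_f$ be indexed by the vertices and faces of a 3-polytope $P$. Suppose $s_f(p_v)=0$ for $v\in f$ and $s_f(p_v)>0$ otherwise. Then $\operatorname{conv}\{p_v\}$ realizes $P$.*

*Proof.* Sum the $s_f$ over the faces containing a given vertex or edge of $P$. This shows that the $p_v$ are distinct vertices of the hull and that edges of $P$ give edges of the hull. Each $s_f$ supports the hull in a proper subset with at least three vertices. So the hull is 3-dimensional, and $f$ gives a facet bounded by the cycle of $f$. Every edge of one of these facets lies in two of them. Since the facet adjacency graph is connected, there are no other facets. ∎

**Lemma 12.** *There is an absolute constant $c>0$ such that every $\delta$-realization of $P$ has the following properties.*

*(a) If $|p'_v-p_v|\le c\delta^2$ for all $v$, and the points $p'_v$ of each face are coplanar, then the $p'_v$ realize $P$.*

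*(b) If $f,g,h$ are distinct faces with a common vertex, the matrix with rows $q_f,q_g,q_h$ has an inverse of norm $O(1/\delta)$.*

*Proof.* We first show that any three vertices $u,v,w$ of a face $f$ span a triangle all of whose heights are at least $\delta/6$. Let $p_vp_w$ be the longest side. Let $g,g'$ be the other faces on the two edges of $f$ at $u$. Only $u$ lies in all of $f,g,g'$. So the function $2-\langle q_g+q_{g'},\cdot\rangle$ vanishes at $p_u$ and is at least $\delta$ on the segment $p_vp_w$. Its gradient has norm at most 6. Hence the distance from $p_u$ to this segment, which is the smallest height, is at least $\delta/6$.

(a) Fix three vertices of a face, and let $d\ge\delta/6$ be the longest side of their triangle. The cross product of two sides has length at least $d\delta/6$, and the perturbation changes it by $O(c\delta^2d)$. So the unit normal changes by $O(c\delta)$, as does the signed distance of every vertex from the plane. Vertices outside the face were at distance at least $\delta/3$. For small $c$ they stay strictly on the same side, and Lemma 11 applies.

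(b) By duality, the triangle $q_fq_gq_h$ has heights at least $\delta/6$. Let $d$ be its longest side. If $v$ is the common vertex, the triangle lies in the plane $\langle\cdot,p_v\rangle=1$, at distance at least $1/3$ from the origin. Hence $|\det(q_f,q_g,q_h)|\ge d\delta/18$. The columns of the adjugate are cross products such as $q_g\times q_h=q_g\times(q_h-q_g)$, and these have length at most $3d$. ∎

*Proof of Theorem 1(a).* Take a $\delta$-realization from Theorem 2, and put $N=\lceil1/(c\delta^2)\rceil$. Round each $p_v$ to a nearest point of $N^{-1}\mathbb Z^3$. Since all faces are triangles, Lemma 12(a) applies. Scaling by $N$ gives integer coordinates of size $O(\delta^{-2})=O(n^{118})$. ∎

## 6. Rounding planes so that they meet in lattice points

For non-triangular faces we round the planes. Clearing all denominators of their intersection points could cost an exponential factor. We avoid this by choosing normals for which the relevant determinants are coprime, and then choosing the offsets by the Chinese remainder theorem. The coprimality argument is a small case of Ekedahl's sieve [5].

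**Lemma 13.** *There is an absolute constant $X_0$ with the following property. Let $\mathcal T$ be a family of 3-element subsets of a finite set $A$, with every pair contained in at most two of them. Suppose that the graph $\Gamma$ joining two elements when they lie in a common triple is planar. Let $X\ge X_0$ and $H\in\mathbb R$, and let $\alpha_f\in\mathbb R^3$ satisfy $|\alpha_f|\le X$ for $f\in A$.*

*Then there are $u_f\in\mathbb Z^3$ and $h_f\in\mathbb Z$ with*
$$|u_f-\alpha_f|\le X^{0.01},\qquad|h_f-H|\le(2X)^{15},$$
*such that for every $t\in\mathcal T$ the system $\langle u_f,x\rangle=h_f$ $(f\in t)$ has a unique solution, and this solution lies in $\mathbb Z^3$.*

*Proof.* Since $\Gamma$ is planar, we can order $A$ so that the set $N(f)$ of earlier neighbours of each $f$ has at most five elements. A triple *ends at* its last element. At most five triples end at $f$: each uses two elements of $N(f)$, and each element is used at most twice. An integer vector is *primitive* if its coordinates have greatest common divisor 1.

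**Step 1: residues at small primes.** By the four colour theorem [9], properly colour $\Gamma$ with the vectors $(1,0,0)$, $(0,1,0)$, $(0,0,1)$ and $(1,1,1)$. Any three of these have determinant $\pm1$.

Form $\Gamma^+$ from $\Gamma$ by making each $N(f)$ a clique. Fix a colour and indices $1\le i<j\le5$. Consider the graph joining the $i$-th and $j$-th elements of $N(f)$, where these exist, for all $f$ of that colour. A subdivision of it is a subgraph of $\Gamma$, so it is planar. Thus $\Gamma^+$ is a union of 41 planar graphs, and all its subgraphs have average degree below 246. It therefore has a proper colouring $\chi:A\to\{1,\dots,246\}$.

Put
$$z=\frac{\ln X}{400},\qquad \Pi=\prod_{p\le z,\ p\text{ prime}}p\ \le4^z\le X^{0.004},\qquad B=\lfloor X^{0.005}\rfloor.$$
For large $X_0$ we have $251\le z\le B$. We prescribe $u_f$ modulo $\Pi$ as follows. Modulo the prime 251 it is $(1,\chi(f),\chi(f)^2)$. Modulo every other prime $p\le z$ it is the colour vector of $f$. This ensures:

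- **(i)** the vectors of any triple of $\mathcal T$ are independent modulo every prime $p\le z$;
- **(ii)** the vectors of any three elements of $N(f)$ are independent modulo 251, hence over $\mathbb Q$.

**Step 2: the normals.** We choose the $u_f$ in order, with the prescribed residues. For a triple $t=\{g,g',f\}$ ending at $f$, write $b_t=u_g\times u_{g'}$ and $D_t=\langle b_t,u_f\rangle$. We require:

- **(iii)** $u_f$ is primitive, and so is $u_f\times u_g$ for every $g\in N(f)$;
- **(iv)** the numbers $D_t$, for the triples $t$ ending at $f$, are pairwise coprime.

Suppose the earlier vectors have been chosen. The $b_t$ are primitive by (iii) and pairwise non-parallel by (ii). The prescribed residues already ensure that no prime $p\le z$ violates (iii) or (iv).

It therefore suffices to choose $u=u_f$ so that no prime $p>z$ divides both $\langle b,u\rangle$ and $\langle b',u\rangle$, for each of the following at most 16 pairs $(b,b')$:

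- the first two standard basis vectors;
- for each $g\in N(f)$, a reduced basis of the lattice $u_g^\perp\cap\mathbb Z^3$;
- each pair $(b_t,b_{t'})$ for distinct triples ending at $f$.

For a pair of the second kind, $b\times b'=\pm u_g$, so $u\times u_g=\pm(\langle b',u\rangle b-\langle b,u\rangle b')$. This vector vanishes modulo $p$ only if both inner products do. Every pair in the list consists of linearly independent primitive vectors of norm $O(X^2)$.

Let $u^0$ have the prescribed residue and satisfy $|u^0-\alpha_f|\le\sqrt3\,\Pi$. Take $u=u^0+\Pi y$ with $y$ uniformly random in $\{1,\dots,B\}^3$. For large $X_0$ we always have $|u-\alpha_f|\le X^{0.01}$.

Fix a pair $(b,b')$, and permute the coordinates so that $\mu=b_2b_3'-b_3b_2'\ne0$. We bound the probability that some prime $p>z$ divides both inner products. Note that $\Pi$ is invertible modulo such a prime.

1. *Primes dividing $\mu$.* There are $O(\log X/\log z)=O(z/\log z)$ of these above $z$. Since $b$ is primitive, each divides $\langle b,u\rangle$ with probability at most $1/p+1/B\le2/z$. The total is $O(1/\log z)$.

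2. *Primes $p\le B$ not dividing $\mu$.* Given $y_1$, the two congruences determine $y_2$ and $y_3$ modulo $p$. The total is at most $\sum_{p>z}4/p^2=O(1/z)$.

3. *Primes $p>B$ not dividing $\mu$.* Such a prime must divide $r=b_3'\langle b,u\rangle-b_3\langle b',u\rangle$. The integer $r$ has size $O(X^5)$ and does not depend on $y_3$. Its coefficient of $y_2$ is $\Pi\mu\neq0$, so $r=0$ with probability at most $1/B$. Given $y_1,y_2$ with $r\ne0$, there are $O(\log X)$ candidate primes. For each of them $(b_3,b_3')\not\equiv(0,0)$, so at most one value of $y_3$ is bad. The total is $O((\log X)/B)$.

All three bounds tend to 0 uniformly as $X\to\infty$. For large $X_0$, some $u$ is therefore good for all the pairs.

**Step 3: the offsets.** Choose the $h_f$ in the same order. Let $t=\{g,g',f\}$ end at $f$. Since $b_t$ is primitive, the map $x\mapsto(\langle u_g,x\rangle,\langle u_{g'},x\rangle)$ from $\mathbb Z^3$ to $\mathbb Z^2$ is onto, with kernel $\mathbb Zb_t$. So the integer solutions of the equations for $g$ and $g'$ form a set $x_t^0+\mathbb Zb_t$. One of them satisfies the equation for $f$ exactly when
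$$h_f\equiv\langle u_f,x_t^0\rangle\pmod{D_t}.$$
By (i), $D_t\ne0$, which also gives uniqueness of the solution. There are at most five such congruences. Their moduli are pairwise coprime and at most $(2X)^3$ in absolute value. So they have a common solution within $(2X)^{15}$ of $H$. ∎

## 7. Proofs of Theorems 1(b) and 3

### Proof of Theorem 1(b)

Take a $\delta$-realization from Theorem 2. At each vertex $v$ choose three incident faces, including all the non-triangular ones. Replace each chosen triangular face by a formal copy, used only at $v$ and carrying the same vector $q_f$. This gives a triple $t_v$. Let $A$ consist of the non-triangular faces and all the copies.

Two faces share at most two vertices, so each pair lies in at most two triples. The incidence graph between the vertices and $A$ is planar, and each vertex $v$ has degree three in it. Replacing each $v$ by a triangle on its three neighbours preserves planarity. Hence $\Gamma$ is planar.

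Apply Lemma 13 with
$$X=C\delta^{-3/0.99},\qquad\alpha_f=Xq_f/3,\qquad H=X^{16},$$
where $C$ is a large absolute constant. Let $x_v\in\mathbb Z^3$ be the solution for $t_v$, and put $p'_v=Xx_v/(3H)$. Then
$$\langle3u_f/X,\;p'_v\rangle=h_f/H\qquad(f\in t_v).$$
The coefficients and right-hand sides differ by $O(X^{-0.99})$ from those of the system $\langle q_f,p_v\rangle=1$ $(f\in t_v)$. By Lemma 12(b), for large $C$,
$$|p'_v-p_v|=O(X^{-0.99}/\delta)\le c\delta^2.$$

A non-triangular face $f$ belongs to $t_v$ for all its vertices $v$, so these vertices remain coplanar. By Lemma 12(a), the points $p'_v$ realize $P$, and hence so do the integer points $x_v$. Finally,
$$|x_v|=O(X^{15})=O(\delta^{-45/0.99})=O(n^{2700}).\qquad∎$$

### Proof of Theorem 3

Multiply the given polytope by 4 and subtract the sum of four affinely independent original vertices. The new vertices $r_v$ are integer vectors with $|r_v|\le8L$, and the origin is an interior point.

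Consider data $(u_v,h_v)\in\mathbb R^3\times\mathbb R$ indexed by the vertices. For a face $t=\{i,j,k\}$ and a vertex $l\notin t$, let $D_t=\det(u_i,u_j,u_k)$. Let $E_{t,l}$ be the $4\times4$ determinant with rows $(u_v,h_v)$ for $v=i,j,k,l$. If $D_t\ne0$, the solution $x_t$ of $\langle u_v,x\rangle=h_v$ $(v\in t)$ satisfies
$$h_l-\langle u_l,x_t\rangle=E_{t,l}/D_t.$$

For the data $(r_v,1)$, all these determinants are nonzero integers and all the ratios are positive. There is an absolute $c'>0$ such that each determinant changes by at most $1/2$ whenever
$$|u_v-r_v|\le c'L^{-2},\qquad|h_v-1|\le c'L^{-3}\qquad\text{for all }v.\tag{6}$$
Under (6), the points $x_t$ realize the dual polytope by Lemma 11, and Cramer's rule gives $|x_t|=O(L^2)$. Consequently, if $N,H>0$ and the scaled data $(u_v/N,h_v/H)$ satisfy (6), then the data $(u_v,h_v)$ give a realization of the dual of size $O(L^2H/N)$.

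*The bound $O(L^{49})$.* Apply Lemma 13 with $A$ the set of vertices, $\mathcal T$ the set of faces, and
$$X=CL^{3/0.99},\qquad N=\frac X{8L},\qquad\alpha_v=Nr_v,\qquad H=\frac{(2X)^{15}L^3}{c'}.$$
For a large absolute constant $C$, the scaled data satisfy (6). The points $x_t$ are integral, and their size is $O(L^6X^{14})=O(L^{49})$.

*The bound $O(L^{3\Delta+5})$.* This is needed only for $\Delta\le14$. Take $u_v=r_v$, $N=1$ and $H=(8L)^{3\Delta}L^3/c'$. Let $h_v$ be a multiple of $\prod_{t\ni v}|D_t|$ nearest to $H$. The same product is used for the "large atomic" matrices of [10], and it is at most $(8L)^{3\Delta}$. So the scaled data satisfy (6). By Cramer's rule every $x_t$ is integral, and its size is $O(L^2H)=O(L^{3\Delta+5})$. ∎
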